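\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}[Theorem]{Problem}

\begin{document}
\title[Dynamics of Ising Lattice Gauge Theory]{A Sharp Dynamical Transition for\\ Three-Dimensional Ising Lattice Gauge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Glauber dynamics for Ising lattice gauge theory on the three-dimensional torus of side $N$ mixes in time $O(\log N)$ throughout the confined phase and in time $\exp(\Theta(N))$ throughout the deconfined phase. The same holds in codimension two in every dimension $d\geq 3$. The main step is strong spatial mixing in cubes up to the critical point. We derive it from a two-replica version of a topological formula of Duncan and Schweinhart, which is valid under arbitrary boundary conditions.
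\end{abstract}
\maketitle

\section{Introduction}
Wegner~\cite{Weg} proposed Ising lattice gauge theory as a system that changes phase without a local order parameter. In three dimensions it puts a spin in $\Z_2$ on each edge of the cubic lattice, and penalizes each plaquette around which the spins sum to one. We treat it together with its analogue in dimension $d\geq 3$, where the spins lie on $(d-2)$-cells and the plaquettes are the $(d-1)$-cells. If $\delta f$ is the set of plaquettes around which a spin assignment $f$ sums to one, then $f$ has probability
$$\nu(f)\propto e^{-\beta|\delta f|}\,.$$
This model is dual to the Ising model on $\Z^d$ with coupling $J$ given by $\tanh J=e^{-\beta}$. Let $\beta_c$ correspond to the critical Ising coupling. Wilson loops obey an area law for $\beta<\beta_c$, the confined phase, and a perimeter law for $\beta>\beta_c$, the deconfined phase~\cite{DS1}.

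Under \textbf{Glauber dynamics}, each spin is resampled at rate one from its conditional law given the others. Let $\tmix(N)$ be the total variation mixing time on the torus $\T_N$ of side $N$. For the Ising model, the thermodynamic critical point also separates logarithmic from exponential mixing~\cite{MO,DSS,Pis,Bod}. For the gauge theory the corresponding question has an additional meaning. When $d=3$ the dynamics describes thermal noise in the loop sector of the toric code~\cite{DKLP}, and slow mixing is what allows that sector to store information.

\begin{Problem}[Dynamical Transition]\label{prob}
Is $\tmix(N)$ logarithmic for every $\beta<\beta_c$ and exponential for every $\beta>\beta_c$?
\end{Problem}

Stahl et al.~\cite{Sta} gave a bottleneck argument for slow mixing at low temperature. Malacan~\cite{Mal} proved slow mixing for large $\beta$ and logarithmic mixing for small $\beta$, for spins on cells of any codimension at least two, and left an intermediate regime open. For $d=3$, in our normalization, his results cover $\beta<0.167$ and $\beta>3.2$, while numerically $\beta_c\approx 1.523$. We answer Problem~\ref{prob} and also find the order of $\log\tmix$ in the slow phase.

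\begin{Theorem}\label{thm:main}
Let $d\geq 3$ and $\beta\neq\beta_c$. There are $c,C>0$ so that the following holds for all large $N$.
\begin{enumerate}
\item If $\beta<\beta_c$ then $\tmix(N)\leq C\log N$. The same bound holds in a cube of side $N$ with any boundary condition.
\item If $\beta>\beta_c$ then $e^{cN}\leq \tmix(N)\leq e^{CN}$.
\end{enumerate}
\end{Theorem}

Most of the work goes into the first part. Hansen and Klausen~\cite{HK} proved that in the confined phase the influence of a boundary condition decays exponentially into the bulk. For a monotone system such weak mixing would imply fast mixing on the torus~\cite{MO}, but the gauge theory is not monotone. We must therefore also show that correlations do not travel \emph{along} a frustrated boundary. For the Ising model at high temperature, the analogous statement is due to Ding, Song, and Sun~\cite{DSS}.

Write $\nu_\Lambda^\xi$ for the theory in a box $\Lambda$ with the outside spins frozen to $\xi$. For a plaquette $e$, let $W_e$ be $-1$ if $e\in\delta f$ and $1$ otherwise. Precise definitions are in Section~\ref{sec:background}.

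\begin{Theorem}[Strong Spatial Mixing]\label{thm:ssm}
Let $d\geq 3$ and $\beta<\beta_c$. There are $c,C>0$ with the following property. Let $\Lambda$ be a box whose sides all have at least $2r+2$ vertices, let $e$ be a plaquette of $\Lambda$, and let $G$ be a function that does not depend on the spins within distance $2r$ of $e$. Then for every boundary condition $\xi$,
$$\big|\Cov_{\nu_\Lambda^\xi}(W_e,G)\big|\leq C\|G\|_\infty e^{-cr}\,.$$
\end{Theorem}

The plaquette $e$ may touch the boundary. Flipping one frozen spin tilts the measure by a bounded function of at most one $W_e$, so this is strong spatial mixing in the usual sense.

The proof starts from an idea of Duncan and Schweinhart~\cite{DS2}. For free and wired boundary conditions, they write the covariance of two Wilson loops as a sum of two terms in the plaquette random cluster model. The first is the probability that the loops are homologous to each other but not to zero. The second is the covariance of the events that each loop is null-homologous. They bound the first term by a dual connection event, and the second by mixing estimates that rely on monotonicity. Those estimates are lost under a frustrated boundary condition. We show that when the random complex is built from two replicas, the homological event accounts for the entire covariance.

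\begin{Definition}\label{def:P}
Let $f,f'$ be independent samples of $\nu_\Lambda^\xi$. Form $P$ by keeping each plaquette of $\Lambda$ outside $\delta f\cup\delta f'$ independently with probability $1-e^{-2\beta}$. For a set $\gamma$ of unfrozen cells, let $W_\gamma(f)=(-1)^{\sum_{s\in\gamma}f(s)}$, and let $[\gamma]$ be the class of $\gamma$ modulo frozen cells and boundaries of plaquettes of $P$. Let $V_{\gamma,\gamma'}$ be the event that $[\gamma]=[\gamma']\neq 0$.
\end{Definition}

\begin{Theorem}\label{thm:formula}
For every $\beta$, $\Lambda$, and $\xi$,
$$\Cov_{\nu_\Lambda^\xi}(W_\gamma,W_{\gamma'})=2\,\E\big[W_\gamma(f)W_{\gamma'}(f)\,;\,V_{\gamma,\gamma'},\ W_\gamma(f)\neq W_\gamma(f')\big]\,.$$
\end{Theorem}

The rule defining $P$ is the plaquette analogue of the two-replica bonds of Chayes, Machta, and Redner~\cite{CMR}, and the dual of $P$ is a double random current~\cite{Aiz}. When $\gamma$ is the boundary of a plaquette, $V_{\gamma,\gamma'}$ forces this current to have two large clusters side by side. Duminil-Copin, Goswami, and Raoufi~\cite{DGR} bounded an event of this kind with one of the two currents free of sources. Here both currents have arbitrary sources on the boundary, and Proposition~\ref{prop:layered} provides the estimate that we need. A manuscript on supercritical sharpness for double random currents is cited in~\cite{GKPPS}. We have not seen it, and we claim no priority for that proposition.

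Our arguments say nothing new about the static behavior at $\beta_c$, and we do not determine the order of the mixing time there. They also use both the group $\Z_2$ and codimension two.

The paper is organized as follows. Section~\ref{sec:background} defines the models and states the results that we quote. Section~\ref{sec:prelim} proves that large clusters of the double current are locally unique. Section~\ref{sec:formulas} proves Theorem~\ref{thm:formula} and translates $V_{\gamma,\gamma'}$ into a dual event. Section~\ref{sec:applications} proves Theorems~\ref{thm:ssm} and~\ref{thm:main}.

\section{Background and Previous Work}\label{sec:background}
Throughout, $d\geq3$ and $x=e^{-\beta}$. Distances and diameters are taken in the supremum norm. The constants $c,C>0$ depend only on $d$ and $\beta$ unless we say otherwise, and may change from line to line.

\subsection{Ising Lattice Gauge Theory}
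We place the gauge theory on the dual lattice. Its spins then correspond to the \emph{squares} of $\Z^d$ or $\T_N$, and its plaquettes correspond to the \emph{edges}. We identify $\Z_2$-valued functions with sets, so addition is symmetric difference. Thus $f$ is a set of squares, and $\delta f$ is the set of edges lying in an odd number of them. The \textbf{sources} of a set of edges are its vertices of odd degree, and a \textbf{cycle} is a set of edges without sources. Every $\delta f$ is a cycle.

A \textbf{box} is a product of $d$ sides. Each side is either an interval or, on the torus, all of $\Z/N\Z$. Intervals on the torus have fewer than $N$ points. A \textbf{rectangle} is a box whose sides are all intervals. We write $\Lambda_n(v)$ for the cube of radius $n$ about $v$ and $\partial\Lambda_n(v)$ for its vertices at distance $n$ from $v$, omitting $v$ when it is the origin. The edges and squares contained in $\Lambda$ are denoted $\Lambda^{(1)}$ and $\Lambda^{(2)}$.

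\begin{Definition}
The measure $\nu_\Lambda^\xi$ is supported on the $f$ that agree with $\xi$ off $\Lambda^{(2)}$, and is given by $\nu_\Lambda^\xi(f)\propto x^{|\delta f\cap\Lambda^{(1)}|}$. For $\Lambda=\T_N$ we write $\nu$.
\end{Definition}

A rectangle $S$ is contractible. Hence every cycle in $S$ equals $\delta g$ for some $g\subset S^{(2)}$, and every $g\subset S^{(2)}$ with $\delta g=0$ is a sum of boundaries of $3$-cells.

\subsection{The Loop Model and the Random Cluster Model}
For a finite graph $H$, the \textbf{loop model} $\ell_H^T$ gives weight $x^{|\eta|}$ to each set of edges $\eta$ with source set $T$. We call a random set of edges $\eta$ \textbf{locally Gibbs} in $\Lambda$ if, for each rectangle $S\subset\Lambda$, its conditional law on $S^{(1)}$ given its other edges is $\ell_S^T$ for some $T$ on the boundary of $S$. The loop model on a cube with sources on the boundary is locally Gibbs. So is $\delta f$ under $\nu_\Lambda^\xi$, because $g\mapsto\delta g$ maps the subsets of $S^{(2)}$ onto the cycles of $S$ with fibers of equal size.

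Let $\phi_H$ be the free random cluster measure with cluster weight $2$ and edge parameter $p=2x/(1+x)$. Then $\beta<\beta_c$ if and only if $p>p_c$. Let $F_T$ be the increasing event that every cluster contains an even number of points of $T$.

Sample $\eta$ from $\ell_H^T$, and form $\omega$ by adding each edge with probability $x$. The joint weight is $x^{|\omega|}(1-x)^{|H^{(1)}\setminus\omega|}$. So $\omega$ has law $\phi_H(\,\cdot\mid F_T)$, and given $\omega$ the set $\eta$ is uniform among the subsets of $\omega$ with sources $T$. We use standard facts about the random cluster model~\cite{Gri} freely, along with the following results.

\begin{Theorem}\label{thm:inputs}
If $p>p_c$, then the following hold.
\begin{enumerate}
\item[(a)] \cite{Bod} There are $W$ and $\alpha>0$ so that $\phi_S(y\leftrightarrow z)\geq\alpha$ for all slabs $S=[1,W]\times[-r,r]^{d-1}$ and all $y,z\in S$.
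\item[(b)] \cite{DGR} Any two random cluster measures on $\Lambda_{2n}$, with arbitrary boundary conditions, have restrictions to $\Lambda_n$ within total variation distance $Ce^{-cn}$. In particular there is a unique infinite volume measure $\phi$.
\item[(c)] \cite{Pis,Bod} Let $\theta=\phi(0\leftrightarrow\infty)>0$ and $\varepsilon>0$. Under $\phi$, the largest cluster of $\omega\cap\Lambda_n$ has at least $(\theta-\varepsilon)|\Lambda_n|$ vertices, except with probability $C_\varepsilon\exp(-c_\varepsilon n^{d-1})$.
\end{enumerate}
If $p<p_c$, then the following holds.
\begin{enumerate}
\item[(d)] \cite{ABF} Under the wired measure on $\Lambda_n$, the origin is joined to $\partial\Lambda_n$ with probability at most $Ce^{-cn}$.
\end{enumerate}
\end{Theorem}

\subsection{The Double Current}
Given independent random edge sets $\eta$ and $\eta'$, their \textbf{double current} is $Q=\eta\cup\eta'\cup B$, where $B$ is an independent Bernoulli percolation with parameter $t=x^2$. For every fixed edge set $F$ and event $A$, requiring $F\subset B$ shows that
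\begin{equation}\label{eq:insertion}
\P(Q\cup F\in A)\leq t^{-|F|}\,\P(Q\in A)\,.
\end{equation}
If $\eta$ and $\eta'$ are loop models on $H$, the weight of a triple with $\eta,\eta'\subset Q$ is
\begin{equation}\label{eq:weight}
x^{|\eta+\eta'|}\,t^{|Q|-|\eta+\eta'|}\,(1-t)^{|H^{(1)}\setminus Q|}\,.
\end{equation}
This is unchanged when the same subset of $Q$ is added to both $\eta$ and $\eta'$, which is a form of the switching lemma~\cite{Aiz}.

Suppose that neither loop model has sources. Then switching and the high temperature expansion give $\P(Q\in F_A)=\langle\prod_{v\in A}\sigma_v\rangle_H^2$, where $\sigma$ is the free Ising model on $H$. Comparing correlations, we obtain the following known fact.

\begin{Lemma}\label{lem:color}
Give independent fair signs to the clusters of the sourceless double current on $H$. The result has the law of $(\sigma_v\sigma'_v)_{v\in H}$ for two independent free Ising configurations.
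\end{Lemma}

\section{Percolation Preliminaries}\label{sec:prelim}
We assume $\beta<\beta_c$ in this section. We first reduce uniqueness of large clusters to connectivity in slabs, by a classical argument (see~\cite{Pis}). A \textbf{layer} of width $W$ in a cube $R$ is a rectangle obtained by shortening one side of $R$ to $W$ vertices.

\begin{Definition}
A random edge set $\omega$ is $(W,\alpha)$\textbf{-layered} in $R$ if the following holds for each layer $S$ of width $W$ and all $y,z\in S$. Given $\omega$ off $S^{(1)}$, the probability that $y$ and $z$ are joined in $\omega\cap S$ is at least $\alpha$.
\end{Definition}

\begin{Lemma}\label{lem:unique}
Let $\omega$ be $(W,\alpha)$-layered in a cube $R$ of radius $r$, and let $e$ be any edge. With probability at least $1-Ce^{-cr}$, the graph $(\omega\setminus e)\cap R$ has exactly one cluster of diameter at least $r/2$, and this cluster meets every face of $R$. The constants depend only on $d$, $W$, and $\alpha$.
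\end{Lemma}
\begin{proof}
Consider a band $\{v\in R: a\leq v_i\leq a+\lfloor r/2\rfloor\}$ and two vertices $y,z$ of its bottom face. Stack disjoint layers $S_1,S_2,\ldots$ in the band, from the bottom up. Let $E_j$ be the event that $y$ and $z$ are both joined to $S_j$, but not to each other, by those edges of $\omega\setminus e$ in the band that have an endpoint below $S_j$.

On $E_j$, choose vertices of $S_j$ joined to $y$ and to $z$. Unless $S_j$ contains $e$, they are joined in $S_j$ with conditional probability at least $\alpha$, and then $E_{j+1}$ fails. If $y$ and $z$ lie in different clusters of the band that both reach its top, then every $E_j$ occurs. By a union bound, with probability $1-Ce^{-cr}$ no band has two crossing clusters.

Next fix directions $i,j$, and choose a direction $k$ different from both. Among $\lfloor(2r+1)/W\rfloor$ disjoint layers orthogonal to $k$, each one not containing $e$ has two given opposite corners joined with conditional probability at least $\alpha$. So with probability $1-Ce^{-cr}$ there is, for every $i$ and $j$, a cluster that crosses $R$ in both directions.

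A cluster of diameter at least $r/2$ crosses some band. Two such clusters, crossing bands in directions $i$ and $j$, must both equal the cluster just found.
\end{proof}

Taking $e$ outside $R$ gives the same conclusion for $\omega$ itself. The next lemma is a version of the theorem of Hansen and Klausen~\cite{HK}. We include a proof of the form that we use.

\begin{Lemma}\label{lem:weak}
For all even sets $T,T'\subset\partial\Lambda_{5n}$, the restrictions of $\ell^T_{\Lambda_{5n}}$ and $\ell^{T'}_{\Lambda_{5n}}$ to $\Lambda_n^{(1)}$ are within total variation distance $Ce^{-cn}$.
\end{Lemma}
\begin{proof}
Couple $\eta$ with $\omega\sim\phi_{\Lambda_{5n}}(\,\cdot\mid F_T)$. Given its edges off a layer $S$, the law of $\omega$ is a random cluster measure conditioned on an increasing event, so it dominates $\phi_S$. By Theorem~\ref{thm:inputs}(a), $\omega$ is layered in every cube.

For $a\in\{n,4n\}$ let $A_a=\Lambda_{a+n}^{(1)}\setminus\Lambda_a^{(1)}$. Let $U_a$ be the event that at most one cluster of $\omega\cap A_a$ meets both $\partial\Lambda_a$ and $\partial\Lambda_{a+n}$. Apply Lemma~\ref{lem:unique} to the cubes of radius $\lfloor n/4\rfloor$ centered on the connected set $\partial\Lambda_{a+\lfloor n/2\rfloor}$. When its conclusion holds for all of them, the large clusters of cubes with adjacent centers intersect, and any crossing of $A_a$ meets one of these clusters. Thus $U_a$ has probability at least $1-Ce^{-cn}$.

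On $U_{4n}$, the event $F_T$ holds if and only if it holds for $\omega\cap A_{4n}$. Indeed, a cluster of the annulus that meets $T$ and does not cross is a cluster of $\omega$, and the parity of the crossing cluster is determined by the others. This has two consequences.

First, given $\omega\cap A_{4n}\in U_{4n}$, the law of $\omega$ in $\Lambda_{4n}$ is an unconditioned random cluster measure with some boundary condition. By Theorem~\ref{thm:inputs}(b), its restriction to $\Lambda_{2n}$ is within $Ce^{-cn}$ of that of $\phi$.

Second, $\eta$ is the sum of a subset of $A_{4n}$ and a uniform cycle of $\omega$. The law of that cycle on $\Lambda_n^{(1)}$ depends only on $\omega\cap\Lambda_n$ and on which vertices of $\Lambda_n$ are joined outside $\Lambda_n^{(1)}$. On $U_n$, this information is determined by $\omega\cap\Lambda_{2n}$. So $\eta\cap\Lambda_n^{(1)}$ is within $Ce^{-cn}$ of a law that does not depend on $T$.
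\end{proof}

The double current has no comparable domination property, and we will reach it through Lemma~\ref{lem:color}. Let $\mu^+$ be the Ising measure obtained from $\phi$ by giving the sign $+$ to the infinite cluster and fair signs to the others.

\begin{Lemma}\label{lem:overlap}
If $\sigma,\sigma'$ are independent samples of $\mu^+$, then $\P\big(\sum_{v\in\Lambda_n}\sigma_v\sigma'_v\leq 0\big)\leq C\exp(-cn^{d-1})$.
\end{Lemma}
\begin{proof}
Construct $\sigma,\sigma'$ from independent $\omega,\omega'\sim\phi$ and independent coins at the vertices, where a finite cluster uses the coin of its lexicographically first vertex. Fix $\varepsilon>0$, small in terms of $\theta$ and $d$.

We first note that the average over $\Lambda_n$ of the translates of a fixed bounded local function is within $\varepsilon$ of its mean, except with probability $C\exp(-cn^d)$. To see this, use Theorem~\ref{thm:inputs}(b) to choose $L$ so that the function depends only on $\Lambda_L$, and its conditional mean given all variables outside $\Lambda_L$ is within $\varepsilon/2$ of its mean. Then apply Azuma's inequality on each residue class modulo $2L+1$.

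Choose $k$ so that the probability $\theta_k$ that the origin lies in a cluster with more than $k$ vertices is at most $\theta+\varepsilon$. Except with probability $C\exp(-cn^{d-1})$, two things hold for all $m=2^jn$ with $j\geq0$. The largest cluster $K_m$ of $\omega\cap\Lambda_m$ has at least $(\theta-\varepsilon)|\Lambda_m|$ vertices, and at most $(\theta+2\varepsilon)|\Lambda_m|$ vertices of $\Lambda_m$ lie in clusters with more than $k$ vertices. For small $\varepsilon$ and large $n$ there is then no room for $K_m$ and $K_{2m}$ to be disjoint. Hence $K_n$ lies in the infinite cluster, and at most $3\varepsilon|\Lambda_n|$ vertices of $\Lambda_n$ lie in finite clusters with more than $k$ vertices. The same applies to $\omega'$.

Define $\tilde\sigma,\tilde\sigma'$ by changing the sign to $+$ on all clusters with more than $k$ vertices. Then $\tilde\sigma_0\tilde\sigma'_0$ is a local function with mean $\theta_k^2\geq\theta^2$. Outside an event of the stated probability, we conclude that $\sum_{\Lambda_n}\sigma_v\sigma'_v\geq(\theta^2-13\varepsilon)|\Lambda_n|>0$.
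\end{proof}

For even $n$, set $\rho=\lceil(\log n)^{3/4}\rceil$. Call a vertex $v$ \textbf{good} for $Q$ if
\begin{enumerate}
\item[(G1)] every cube of radius $\rho$ in $\Lambda_n(v)$ is joined to $\partial\Lambda_{2n}(v)$, and
\item[(G2)] there is a cluster $K_v$ of $Q\cap\Lambda_n(v)$ so that at most $n^{7d/8}$ vertices of $\Lambda_{n/2}(v)$ are joined to $\partial\Lambda_n(v)$ without belonging to $K_v$.
\end{enumerate}
This depends only on the edges of $\Lambda_{2n}(v)$.

\begin{Proposition}\label{prop:good}
Let $Q$ be the double current of $\ell^T_{\Lambda_{10n}}$ and $\ell^{T'}_{\Lambda_{10n}}$. The probability that the origin is good tends to one as $n\to\infty$, uniformly in $T,T'\subset\partial\Lambda_{10n}$.
\end{Proposition}

The proof sets the counting argument of Aizenman, Kesten, and Newman~\cite{AKN}, in the form given in~\cite{GGR,Cer}, against the isoperimetric inequality. The use of a surface order estimate to reach a scale $\rho=o(\log n)$ is taken from~\cite{DGRS,Sev}.

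\begin{proof}
\emph{Step 1: condition (G1).} Let $Y\subset\Lambda_n$ be a cube of radius $\rho$, and let $Y'$ be a translate of $Y$ outside $\Lambda_{2n}$. Consider the sourceless double current on a much larger cube $H$, with signs as in Lemma~\ref{lem:color}. If $Y$ is not joined to $\partial\Lambda_{2n}$, then no cluster meets both $Y$ and $Y'$. The product of the sums of the signs over $Y$ and over $Y'$ is then nonpositive with conditional probability at least $1/2$.

As $H\nearrow\Z^d$, the free Ising measure converges to the equal mixture of $\mu^+$ and its negative. By Lemma~\ref{lem:overlap}, for all large $H$ the cube $Y$ fails to be joined to $\partial\Lambda_{2n}$ with probability at most $C\exp(-c\rho^{d-1})$. We take a union bound over $Y$, and then change the sources using Lemma~\ref{lem:weak}. Since $\rho^{d-1}\geq(\log n)^{3/2}$, condition (G1) fails for $Q$ with probability at most $n^{-d}$ when $n$ is large.

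For the remaining steps, call a cluster of $Q\cap\Lambda_n$ \emph{long} if it meets $\partial\Lambda_n$. Fix $m\in[n/2,n)$, write $u(K)=|K\cap\Lambda_m|$, and put $b=(d-1)/d>1/2$. Let $k_m$ be the expected number of long clusters that meet $\Lambda_m$, and let
$$I_m=\E\sum\nolimits' u(K)^b\,,$$
where the sum runs over all long clusters except one with the largest $u(K)$. Let $X$ be the number of edges of $\Lambda_m$ whose endpoints lie in different long clusters. All factors $n^{o(1)}$ below depend only on $n$, $d$, and $\beta$.

\emph{Step 2: isoperimetry.} We claim that
\begin{equation}\label{eq:iso}
I_m\leq n^{o(1)}(1+\E X)\,.
\end{equation}
Partition $\Lambda_m$ into a cubic grid of tiles whose sides have between $2\rho+1$ and $4\rho+2$ vertices. On (G1), every tile meets a long cluster. Let $g(K)$ be the number of tiles meeting $K$, and let $K^\circ$ be a long cluster that maximizes $g$.

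Suppose that a long cluster $K$ meets at most three quarters of the tiles. By the isoperimetric inequality in the grid~\cite{BL}, at least $c\,g(K)^b$ of its tiles are adjacent to a tile that misses $K$, and such a tile meets another long cluster. If instead $K\neq K^\circ$ meets more than three quarters of the tiles, then at least half of all tiles meet both $K$ and $K^\circ$.

Let $M$ count the ordered pairs $y,z\in\Lambda_m$ at distance at most $12\rho$ that lie in different long clusters. The two cases show that, on (G1),
$$M\geq c\sum_{K\neq K^\circ}g(K)^b\geq c\rho^{-d}\sum\nolimits'u(K)^b\,.$$

For each pair $y,z$ at distance at most $12\rho$, fix a path $e_1,\ldots,e_l$ from $y$ to $z$ in $\Lambda_m$ with $l\leq12d\rho$. Suppose that the pair is counted by $M$, and let $i$ be the first index for which $Q\cup\{e_1,\ldots,e_i\}$ joins $y$ to $z$ in $\Lambda_n$. Then the endpoints of $e_i$ lie in different long clusters of $Q\cup\{e_1,\ldots,e_{i-1}\}$. Each edge lies on at most $(C\rho)^{2d}$ of the paths, so~\eqref{eq:insertion} gives
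$$\E M\leq(C\rho)^{2d}\,t^{-12d\rho}\,\E X=n^{o(1)}\,\E X\,.$$
The failure of (G1) contributes $O(1)$ to $I_m$, and~\eqref{eq:iso} follows.

\emph{Step 3: counting edges between clusters.} Condition on $\eta$ and $\eta'$. For a set of vertices $A$, let $h(A)$ be the sum of $1_{e\in B}-t$ over the edges $e\in\Lambda_m^{(1)}\setminus(\eta\cup\eta')$ with an endpoint in $A$. Let $U$ be the union of the long clusters. An edge counted by $X$ is not in $Q$. It appears twice in $\sum_Kh(K)$ and once in $h(U)$, while every other edge appears equally often in both. Therefore
$$tX=h(U)-\sum_{K\text{ long}}h(K)\,.$$

Exploring the cluster $K$ of a given vertex one edge at a time exhibits $h(K)$ as a partial sum of independent bounded centered variables, with at most $2d\,u(K)$ terms. Exploring from $\partial\Lambda_n$ does the same for $h(U)$, with at most $Cn^d$ terms. Apply Hoeffding's inequality, with a union bound over the starting vertex and the number of terms. Except with probability $n^{-d}$, we have $|h(K)|\leq Cu(K)^{1/2}\log n$ for all $K$, and $|h(U)|\leq Cn^{d/2}\log n$. Hence
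\begin{equation}\label{eq:akn}
\E X\leq n^{o(1)}\Big(n^{d/2}+\E\sum\nolimits'u(K)^{1/2}\Big)\,,
\end{equation}
where the omitted cluster has been absorbed into the first term.

\emph{Step 4: iteration.} For all $\varepsilon>0$ and $u\geq1$ we have $u^{1/2}\leq\varepsilon u^b+\varepsilon^{-d/(d-2)}$. Insert this into~\eqref{eq:iso} and~\eqref{eq:akn}, with $\varepsilon=n^{-o(1)}$ chosen so that the coefficient of $I_m$ on the right is $1/2$. We obtain
\begin{equation}\label{eq:Im}
I_m\leq n^{o(1)}\big(k_m+n^{d/2}\big)\,.
\end{equation}
Let $w=\lfloor n/(8d)\rfloor$. A long cluster that meets $\Lambda_{m-w}$ has $u(K)\geq w$, so $(k_{m-w}-1)w^b\leq I_m$. As $b>1/2$, for large $n$ this gives
$$k_{m-w}\leq n^{-1/2}k_m+n^{d/2}\,.$$
Start from $m=\lfloor3n/4\rfloor$, where $k_m\leq Cn^d$. After $d$ iterations we reach an $m\geq n/2$ with $k_m\leq Cn^{d/2}$.

For this $m$, \eqref{eq:Im} and Markov's inequality show that $\sum'u(K)^b\leq n^{d/2+1/4}$ with probability tending to one. Then $\sum'u(K)\leq n^{(d/2+1/4)/b}\leq n^{7d/8}$, which is (G2).
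\end{proof}

\begin{Proposition}\label{prop:layered}
There are $W$ and $\alpha>0$, depending only on $d$ and $\beta$, with the following property. If $\eta$ and $\eta'$ are independent and locally Gibbs in a cube $R$, then their double current is $(W,\alpha)$-layered in $R$.
\end{Proposition}
\begin{proof}
Fix $\varepsilon>0$, small in terms of $d$. Choose $n$ large enough that the probability in Proposition~\ref{prop:good} is at least $1-\varepsilon$, and put $W=20n+1$. Let $S$ be a layer, and condition on $(\eta,\eta',B)$ off $S^{(1)}$. In the middle hyperplane of $S$, take a maximal cubic grid of points $v$, with spacing $n/2$, for which $\Lambda_{10n}(v)\subset S$. The grid has dimension $d-1\geq2$, and every vertex of $S$ is within $11n$ of it.

Suppose that $v$ and $v'$ are neighbors in the grid and both are good. By (G1), at least $c(n/\rho)^d$ vertices of $\Lambda_{n/2}(v)\cap\Lambda_{n/2}(v')$ are joined to $\partial\Lambda_{2n}(v)$, and hence to both $\partial\Lambda_n(v)$ and $\partial\Lambda_n(v')$. For large $n$ this number exceeds $2n^{7d/8}$. By (G2), the clusters $K_v$ and $K_{v'}$ intersect.

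Given $(\eta,\eta',B)$ off $\Lambda_{10n}(v)^{(1)}$, the point $v$ is good with probability at least $1-\varepsilon$. Any $k$ grid points include $k/49^d$ that are pairwise more than $12n$ apart. So the $k$ points are all bad with probability at most $\varepsilon^{k/49^d}$.

If two grid points are not joined by a path of good points, then some $*$-connected set $D$ of bad points meets every path between them~\cite[Lemma 2.1]{DP}. This set comes within $|D|$ grid steps of one of the two points. That is clear if $|D|$ is at least the side of the grid. Otherwise the complement of the bounding box of $D$ is connected, so one of the points lies in that box. The failure probability is thus at most $\sum_{k\ge1}C_d^k\varepsilon^{k/49^d}$, which is at most $1/2$ for small $\varepsilon$.

Finally let $y,z\in S$, and let $F$ consist of the edges of $S\cap\Lambda_{12n}(y)$ and of $S\cap\Lambda_{12n}(z)$. If the grid points nearest to $y$ and $z$ are joined by good points, then $Q\cup F$ joins $y$ to $z$ in $S$. By~\eqref{eq:insertion} we may take $\alpha=\frac12t^{2d(24n+1)^d}$.
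\end{proof}

\section{Topological Formulas}\label{sec:formulas}
We return to Definition~\ref{def:P}, with $\beta$ arbitrary. The complement $Q=\Lambda^{(1)}\setminus P$ is the double current of $\delta f$ and $\delta f'$. The boundary $\partial e$ of a plaquette, modulo frozen cells, is the set of squares of $\Lambda$ that contain the edge $e$. Thus $W_e=\pm W_{\partial e}$, with a sign fixed by $\xi$. Let
$$Z(P)=\{g\subset\Lambda^{(2)}:\delta g\subset Q\}$$
be the group of cocycles of $P$. By linear algebra over $\Z_2$, we have $[\gamma]=0$ if and only if $W_\gamma(g)=1$ for all $g\in Z(P)$.

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Set $\tau=f+f'$, which belongs to $Z(P)$. The weight of $(f,f',P)$ is~\eqref{eq:weight}, and it depends only on $(\tau,P)$. So given $(\tau,P)$, the field $f$ is uniform on a coset of $Z(P)$. Write $\nabla G=G(f)-G(f')$. Then
$$\nabla W_\gamma\,\nabla W_{\gamma'}=4\,W_\gamma(f)W_{\gamma'}(f)\,1_{\{W_\gamma(\tau)=W_{\gamma'}(\tau)=-1\}}\,.$$
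The conditional mean of $W_\gamma(f)W_{\gamma'}(f)$ vanishes unless $[\gamma]=[\gamma']$. Moreover $W_\gamma(\tau)=-1$ implies $[\gamma]\neq0$. Therefore
\begin{equation}\label{eq:vanish}
\E\big[\nabla W_\gamma\,\nabla W_{\gamma'}\mid\tau,P\big]=0\qquad\text{off }V_{\gamma,\gamma'}\,.
\end{equation}
On $V_{\gamma,\gamma'}$ we have $W_\gamma(\tau)=W_{\gamma'}(\tau)$. The formula now follows from the identity $\Cov(W_\gamma,W_{\gamma'})=\frac12\E[\nabla W_\gamma\nabla W_{\gamma'}]$.
\end{proof}

For $\Delta\subset\Lambda^{(2)}$, let $\mathcal V(\gamma,\Delta)$ be the union of the events $V_{\gamma,\gamma'}$ over all $\gamma'\subset\Delta$.

\begin{Corollary}\label{cor:formula}
If $G$ depends only on the spins in $\Delta$, then
$$\big|\Cov_{\nu_\Lambda^\xi}(W_\gamma,G)\big|\leq2\|G\|_\infty\,\P\big(\mathcal V(\gamma,\Delta)\big)\,.$$
\end{Corollary}
\begin{proof}
The function $G$ is a linear combination of the $W_{\gamma'}$ with $\gamma'\subset\Delta$. By~\eqref{eq:vanish}, the conditional mean of $\nabla W_\gamma\nabla G$ vanishes off $\mathcal V(\gamma,\Delta)$. It is at most $4\|G\|_\infty$ in absolute value everywhere.
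\end{proof}

\begin{Lemma}\label{lem:twoarms}
Let $R\subset\Lambda$ be a cube that contains the edge $e$ and no square of $\Delta$. On $\mathcal V(\partial e,\Delta)$, the endpoints of $e$ are joined in $Q\setminus e$ but not in $(Q\setminus e)\cap R$.
\end{Lemma}
\begin{proof}
Since $[\partial e]\neq0$, some $g\in Z(P)$ has $e\in\delta g$. The cycle $\delta g$ lies in $Q$, so $e\in Q$ and its endpoints are joined in $Q\setminus e$.

Suppose that they were joined inside $R$. Together with $e$, the path would form a cycle in $Q\cap R$, equal to $\delta g'$ for some $g'\subset R^{(2)}$. Then $g'\in Z(P)$ and $W_{\partial e}(g')=-1$, while $W_{\gamma'}(g')=1$ for all $\gamma'\subset\Delta$. So $[\partial e]\neq[\gamma']$ for every such $\gamma'$, a contradiction.
\end{proof}

\section{Applications}\label{sec:applications}
We begin with the static result, and then treat the three bounds of Theorem~\ref{thm:main} separately.

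\begin{proof}[Proof of Theorem~\ref{thm:ssm}]
We may assume that $r$ is large. Let $y$ be an endpoint of $e$. Choose a cube $R\subset\Lambda$ of radius $r$ containing $e$, so that each face of $R$ either lies in the boundary of $\Lambda$ or is at distance at least $r$ from $y$. Then $G$ depends only on the spins in $\Delta=\Lambda^{(2)}\setminus R^{(2)}$.

On $\mathcal V(\partial e,\Delta)$, Lemma~\ref{lem:twoarms} shows that the endpoints of $e$ lie in different clusters of $(Q\setminus e)\cap R$. Each of them reaches a face through which a path in $\Lambda$ leaves $R$, so each has diameter at least $r-1$. Since $\delta f$ and $\delta f'$ are independent and locally Gibbs, Proposition~\ref{prop:layered} and Lemma~\ref{lem:unique} bound the probability of this by $Ce^{-cr}$. Corollary~\ref{cor:formula} completes the proof.
\end{proof}

To pass from spatial mixing to the dynamics, we use the entropy recursion of Cesi~\cite{Ces} and of Dai Pra, Paganoni, and Posta~\cite{DPP}. For a function $h\geq0$, write $\Ent_sh$ for its entropy in the spin $s$ given all the others, and $\Ent_{\Lambda'}h$ for its entropy given the spins off $\Lambda'^{(2)}$.

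\begin{proof}[Proof of Theorem~\ref{thm:main}, confined case]
Let $\kappa(\Lambda)$ be the least constant so that, for every $\mu=\nu_\Lambda^\xi$ and every $h\geq0$,
\begin{equation}\label{eq:AT}
\Ent_\mu h\leq\kappa(\Lambda)\sum_{s\in\Lambda^{(2)}}\mu(\Ent_sh)\,.
\end{equation}
Let $\kappa(m)$ be its supremum over the boxes, in $\Z^d$ or in any torus, whose sides all have length in $(m/3,m]$. This is finite, because these measures have densities bounded above and below with respect to the uniform product measure. We will show that
\begin{equation}\label{eq:recursion}
\kappa(m)\leq(1+Cm^{-1/2})\,\kappa(3m/4)\qquad\text{for large }m.
\end{equation}

Let $\Lambda$ have all sides in $(m/4,m]$, and suppose that one side has length $n>3m/4$. Put $w=\lfloor\sqrt m\rfloor$ and $k=\lfloor\sqrt m/10\rfloor$. For each $1\leq j\leq k$ we cover this side by two intervals.
\begin{itemize}
\item If the side is $[1,n]$, take $[1,a+w]$ and $[a,n]$, where $a=\lceil2n/5\rceil+j(w+1)$.
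\item If it is $\Z/n\Z$, take $[a,a+\lfloor n/2\rfloor+w]$ and $[a+\lfloor n/2\rfloor,a+n+w]$, where $a=j(w+1)$.
\end{itemize}
This gives boxes $\Lambda'$ and $\Lambda''$ whose new sides have length in $(m/4,3m/4]$. Their intersection $O$ consists of one or two boxes of width $w+1$, and the intersections for different $j$ are disjoint.

Let $A$ be the set of squares of $\Lambda$ not contained in $\Lambda''$, and let $A'$ be the set of those not contained in $\Lambda'$. The joint law of $(f_A,f_{A'})$ is a product of three factors: a function of $f_A$, a function of $f_{A'}$, and the partition function $\mathcal Z(f_A,f_{A'})$ of $O$.

Flipping a square $s\in A$ changes $\delta f$ on at most one edge $e$ of $O$. This multiplies the weight in $O$ by a function $g\in[x,x^{-1}]$ that is affine in $W_e$. A square $s'\in A'$ similarly gives an edge $e'$ and a function $g'$, with $e'$ at distance at least $w$ from $e$. Let $\nu_O$ be the conditional measure in $O$. By Theorem~\ref{thm:ssm},
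$$\frac{\mathcal Z(f_A+s,f_{A'}+s')\,\mathcal Z(f_A,f_{A'})}{\mathcal Z(f_A+s,f_{A'})\,\mathcal Z(f_A,f_{A'}+s')}=\frac{\nu_O(gg')}{\nu_O(g)\,\nu_O(g')}=1+O(e^{-cw})\,.$$
(The ratio is one if $e$ and $e'$ lie in different components of $O$.) Telescoping over at most $Cm^{2d}$ pairs of flips gives the analogous bound for arbitrary changes of $f_A$ and $f_{A'}$. Summing over the changed configurations, we find
$$\left|\frac{\mu(f_A,f_{A'})}{\mu(f_A)\,\mu(f_{A'})}-1\right|\leq\varepsilon:=Cm^{2d}e^{-cw}\,.$$

Now suppose that $\mu(h)=1$, and let $h_A$ and $h_{A'}$ be the conditional means of $h$ given $f_A$ and $f_{A'}$. By Jensen's inequality, the last display, and Pinsker's inequality,
\begin{align*}
\Ent_\mu h_A+\Ent_\mu h_{A'}-\Ent_\mu h&\leq\log\mu(h_Ah_{A'})\leq\mu\big((h_A-1)(h_{A'}-1)\big)\\
&\leq\varepsilon\,\|h-1\|_{L^1(\mu)}^2\leq2\varepsilon\Ent_\mu h\,.
\end{align*}
We also have $\Ent_\mu h=\mu(\Ent_{\Lambda''}h)+\Ent_\mu h_A$, and likewise for $\Lambda'$ and $A'$. Hence
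$$(1-2\varepsilon)\Ent_\mu h\leq\mu(\Ent_{\Lambda'}h)+\mu(\Ent_{\Lambda''}h)\,.$$

Apply~\eqref{eq:AT} in $\Lambda'$ and $\Lambda''$, and average over $j$. Each square is counted twice for at most one $j$. So $\kappa(\Lambda)$ is at most $(1+1/k)/(1-2\varepsilon)$ times the largest constant among the smaller boxes. Doing this in at most $d$ directions proves~\eqref{eq:recursion}. It follows that $\bar\kappa=\sup_m\kappa(m)$ is finite.

Let $h_u$ be the density at time $u$ of the dynamics on the torus or in a cube. Jensen's inequality gives $\Cov_s(h,\log h)\geq\Ent_sh$, so
$$\frac{d}{du}\Ent_\mu h_u=-\sum_s\mu\big(\Cov_s(h_u,\log h_u)\big)\leq-\frac{1}{\bar\kappa}\Ent_\mu h_u\,.$$
The initial entropy is at most $CN^d$. By Pinsker's inequality, the mixing time is at most $C\log N$.
\end{proof}

For the deconfined phase, set $\mathcal E(G)=\sum_s\nu\big[(G(f+s)-G(f))^2\big]$. This is comparable to the Dirichlet form of the dynamics. If $t_{\mathrm{rel}}$ is the supremum of $\Var_\nu G/\mathcal E(G)$, then $c\,t_{\mathrm{rel}}\leq\tmix\leq CN^dt_{\mathrm{rel}}$~\cite{LP}. It is therefore enough to bound $t_{\mathrm{rel}}$. The lower bound uses the bottleneck of~\cite{Sta,Mal}, with the Peierls estimate replaced by sharpness for the dual model.

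\begin{proof}[Proof of Theorem~\ref{thm:main}, deconfined case, lower bound]
Call $f$ \emph{sparse} if no path in $\delta f$ joins two vertices at distance at least $N/10$. The law of $\delta f$ is $\ell^\varnothing_{\T_N}$ conditioned on being null-homologous. Given the coupled random cluster configuration, the class of $\eta$ is uniform on a subgroup of $H_1(\T_N;\Z_2)$. So the conditioning event has probability at least $2^{-d}$. Since $\eta\subset\omega$, Theorem~\ref{thm:inputs}(d) shows that $f$ is sparse except with probability $CN^de^{-cN}$.

For sparse $f$, fill each component of $\delta f$ by a set of squares in the smallest rectangle containing that component. Adding these fillings to $f$ gives a $2$-cycle. Its class $\chi(f)\in H_2(\T_N;\Z_2)$ does not depend on the fillings.

Suppose that $f$ and $f+s$ are both sparse. The components in which $\delta f$ and $\delta(f+s)$ differ all touch $s$. So the two $2$-cycles can be chosen to agree outside a cube of radius $N/10+2$, and $\chi(f)=\chi(f+s)$.

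Adding a $2$-cycle to $f$ preserves $\nu$ and sparseness, and it translates $\chi$. Let $G$ be a nontrivial character of $\chi(f)$ when $f$ is sparse, and zero otherwise. Then $G$ has mean zero and, for large $N$, variance at least $1/2$. Also $G(f+s)=G(f)$ unless one of $f$ and $f+s$ fails to be sparse. Since $\nu(f+s)\leq x^{-4}\nu(f)$, we get $\mathcal E(G)\leq CN^{2d}e^{-cN}$.
\end{proof}

The upper bound holds for every $\beta$. It adapts the canonical paths of Jerrum and Sinclair~\cite{JS} by closing up their two defects with a string of length $O(N)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}, deconfined case, upper bound]
We claim that for every set of squares $\tau$ there is a sequence $0=g_0,g_1,\ldots,g_M=\tau$ with three properties: $M=\lfloor N^C\rfloor$, consecutive terms differ in at most one square, and $|\delta g_k\setminus\delta\tau|\leq CN$ for all $k$.

Assume the claim, and let $f,f'$ be independent samples of $\nu$ with $\tau=f+f'$. For each $k$, the map $(f,f')\mapsto(f+g_k,f'+g_k)$ preserves $\tau$, so it is an involution. It increases $|\delta f|+|\delta f'|$ by at most $2|\delta g_k\setminus\delta\tau|$. Therefore
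$$2\Var_\nu G\leq M\sum_{k<M}\E\big[(G(f+g_{k+1})-G(f+g_k))^2\big]\leq M^2e^{CN}\mathcal E(G)\,,$$
which is the desired bound.

It remains to prove the claim. Call a set of squares \emph{sweepable} if it can be built from $0$ by polynomially many single flips, passing only through sets $g$ with $|\delta g|\leq CN$.

Use coordinates in $\{0,\ldots,N-1\}$. Let $\pi(v)$ be the path from the origin to $v$ that increases the coordinates in order, and let $L_i$ be the $i$th coordinate axis. For an edge $e=\{y,z\}$ in direction $i$, define
$$\zeta_e=e+\pi(y)+\pi(z)+\lambda_eL_i\,,$$
where $\lambda_e=1$ if $e$ joins the levels $N-1$ and $0$, and $\lambda_e=0$ otherwise.

The parts of $\pi(y)$ and $\pi(z)$ in directions after $i$ are parallel, and they span a strip of at most $dN$ squares. If $\lambda_e=0$, this strip has boundary $\zeta_e$. If $\lambda_e=1$, its boundary differs from $\zeta_e$ by $L_i$ and a line parallel to $L_i$. These two lines bound a cylinder, which can be built one ring of $N$ squares at a time. In either case $\zeta_e=\delta b_e$ for a sweepable $b_e$.

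Decompose the cycle $D=\delta\tau$ into circuits, and list its edges circuit by circuit, in order along each. The set $D_k$ of the first $k$ edges has at most two sources. So $\sum_{e\in D_k}\zeta_e$ differs from $D_k$ by at most two paths $\pi(v)$ and $d$ axes. Adding the $b_e$ in this order, one flip at a time, thus respects the required bound.

Since $D$ is null-homologous, it has an even number of edges with $\lambda_e=1$ in each direction. Hence $\sum_{e\in D}\zeta_e=D$, and what remains to be added is a $2$-cycle. This is a sum of boundaries of $3$-cells and of coordinate $2$-tori, each used at most once and each sweepable. Adding them in turn proves the claim.
\end{proof}

\begin{thebibliography}{GKPPS}
\bibitem[ABF]{ABF} M.~Aizenman, D.~Barsky, and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.
\bibitem[Aiz]{Aiz} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86, 1982.
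\bibitem[AKN]{AKN} M.~Aizenman, H.~Kesten, and C.~Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111, 1987.
\bibitem[BL]{BL} B.~Bollob\'as and I.~Leader. Edge-isoperimetric inequalities in the grid. \emph{Combinatorica} 11, 1991.
\bibitem[Bod]{Bod} T.~Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132, 2005.
\bibitem[Cer]{Cer} R.~Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.} 43, 2015.
\bibitem[Ces]{Ces} F.~Cesi. Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields. \emph{Probab. Theory Related Fields} 120, 2001.
\bibitem[CMR]{CMR} L.~Chayes, J.~Machta, and O.~Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93, 1998.
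\bibitem[DGR]{DGR} H.~Duminil-Copin, S.~Goswami, and A.~Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374, 2020.
\bibitem[DGRS]{DGRS} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, and F.~Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} 172, 2023.
\bibitem[DKLP]{DKLP} E.~Dennis, A.~Kitaev, A.~Landahl, and J.~Preskill. Topological quantum memory. \emph{J. Math. Phys.} 43, 2002.
\bibitem[DP]{DP} J.-D.~Deuschel and A.~Pisztora. Surface order large deviations for high-density percolation. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem[DPP]{DPP} P.~Dai Pra, A.~M.~Paganoni, and G.~Posta. Entropy inequalities for unbounded spin systems. \emph{Ann. Probab.} 30, 2002.
\bibitem[DS1]{DS1} P.~Duncan and B.~Schweinhart. A sharp deconfinement transition for Potts lattice gauge theory in codimension two. arXiv:2308.07534.
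\bibitem[DS2]{DS2} P.~Duncan and B.~Schweinhart. A topological formula for Potts lattice gauge theory correlations. arXiv:2607.02434.
\bibitem[DSS]{DSS} J.~Ding, J.~Song, and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem[GGR]{GGR} A.~Gandolfi, G.~Grimmett, and L.~Russo. On the uniqueness of the infinite cluster in the percolation model. \emph{Comm. Math. Phys.} 114, 1988.
\bibitem[GKPPS]{GKPPS} T.~Gunaratnam, D.~Krachun, C.~Panagiotis, R.~Panis, and F.~Severo. Supercritical sharpness for the random cluster representation of real-valued spin models. arXiv:2608.18045.
\bibitem[Gri]{Gri} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem[HK]{HK} U.~T.~Hansen and F.~R.~Klausen. The supercritical loop O(1) and random current models: uniqueness and mixing. arXiv:2603.28520.
\bibitem[JS]{JS} M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22, 1993.
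\bibitem[LP]{LP} D.~Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}, second edition. AMS, 2017.
\bibitem[Mal]{Mal} A.~Malacan. Slow and rapid mixing in $\Z_2$ hyperlattice gauge theory. arXiv:2611.19051.
\bibitem[MO]{MO} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region, I and II. \emph{Comm. Math. Phys.} 161, 1994.
\bibitem[Pis]{Pis} A.~Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem[Sev]{Sev} F.~Severo. Slab percolation for the Ising model revisited. \emph{Electron. Commun. Probab.} 29, 2024.
\bibitem[Sta]{Sta} C.~Stahl et al. Slow mixing and emergent one-form symmetries in three-dimensional $\Z_2$ gauge theory. Preprint, 2026.
\bibitem[Weg]{Weg} F.~Wegner. Duality in generalized Ising models and phase transitions without local order parameters. \emph{J. Math. Phys.} 12, 1971.
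\end{thebibliography}
\end{document}
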